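\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmF}{Frankl's Theorem}
\newtheorem*{thmVT}{Vlassis--Thomas Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Cross-dependent families beyond the binomial norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
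Let $\cF_1,\dots,\cF_s\subset 2^{[n]}$ be families from which one cannot pick pairwise disjoint sets, one from each. Frankl proved that their binomial norms add up to at most $(s-1)(n+1)$. We find the exact maximum for arbitrary weights on the layers and determine the cases of equality in Frankl's bound. The binomial norm is a multiple of the average of the biased measures $\mu_p$, and our main result removes this averaging. If $s$ exceeds an absolute constant, then $\min_i\mu_p(\cF_i)\le 1-(1-p)^{s-1}$ for all $p\le 1/s$. Both the bound and the range of $p$ are best possible. For every $s$ we show that $\min_i\mu_{1/s}(\cF_i)<9/10$. We also obtain the rainbow Erd\H{o}s Matching Conjecture for $s\ge s_0$ and $n\ge s(k+C\sqrt k)$, where $s_0$ and $C$ do not depend on $k$.
\end{abstract}

\section{Introduction}

Write $[n]=\{1,\dots,n\}$ and consider a family $\cF\subset 2^{[n]}$. Its \emph{density} on layer $j$ is $\varphi(j)=|\cF\cap\binom{[n]}{j}|/\binom nj$, and its \emph{binomial norm} is $\|\cF\|=\varphi(0)+\dots+\varphi(n)$. The densities of $\cF_i$ are denoted by $\varphi_i(j)$. An \emph{up-set} is a family closed under taking supersets.

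\begin{definition}
We call $\cF_1,\dots,\cF_s\subset 2^{[n]}$ \emph{$d$-cross-dependent} if no pairwise disjoint sets $F_1\in\cF_1,\dots,F_s\in\cF_s$ have total size at most $d$. For $d=n$ we say \emph{cross-dependent}.
\end{definition}

The study of this property goes back to Kleitman \cite{Kl}. The maximum of $\sum_i|\cF_i|$ was found by Frankl and Kupavskii \cite{FK1}. Our starting point is the main result of \cite{F1}.

\begin{thmF}[\cite{F1}]
Cross-dependent families $\cF_1,\dots,\cF_s\subset 2^{[n]}$ satisfy
\begin{equation}\label{eq:frankl}
\|\cF_1\|+\dots+\|\cF_s\|\le (s-1)(n+1).
\end{equation}
\end{thmF}

\begin{example}[\cite{F1}]\label{ex}
Take $Y\subset[n]$ and nonnegative integers $t_i$ with sum $|Y|+1$. The families $\cF_i=\{F\subset[n]:|F\cap Y|\ge t_i\}$ are cross-dependent and attain equality in \eqref{eq:frankl}.
\end{example}

Our first theorem shows that the case $Y=[n]$ of this example is optimal for every way of weighting the layers.

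\begin{theorem}\label{th:weights}
Let $0\le d\le n$, let $\cF_1,\dots,\cF_s\subset 2^{[n]}$ be $d$-cross-dependent, and let $w_i(j)\ge0$ be arbitrary. Then
\begin{equation}\label{eq:weights}
\sum_{i=1}^s\sum_{j=0}^n w_i(j)\varphi_i(j)\le\max_{t_1+\dots+t_s=d+1}\ \sum_{i=1}^s\sum_{j=t_i}^n w_i(j),
\end{equation}
the maximum being over nonnegative integers $t_i$.
\end{theorem}

The families $\{F:|F|\ge t_i\}$ show that \eqref{eq:weights} is always best possible. For $d=n$ and $w_i(j)=1$ it is \eqref{eq:frankl}.

Next we settle the case of equality. Families equal to $2^{[n]}$ play no role and may be discarded. If two families remain, then $\cF_1$ is any up-set and $\cF_2=\{F:[n]\setminus F\notin\cF_1\}$. With more families the situation is rigid.

\begin{theorem}\label{th:equality}
Let $s\ge3$ and let $\cF_1,\dots,\cF_s$ be cross-dependent families, all different from $2^{[n]}$. Then equality holds in \eqref{eq:frankl} only for the families of Example~\ref{ex}.
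\end{theorem}

A \emph{$p$-random} set contains each element independently with probability $p$. Let $\mu_p(\cF)$ be the probability that it belongs to $\cF$. Since $\|\cF\|=(n+1)\int_0^1\mu_p(\cF)\,dp$, inequality \eqref{eq:frankl} yields
\[
\min_i\int_0^1\mu_p(\cF_i)\,dp\le\frac{s-1}{s}=\int_0^1\bigl(1-(1-p)^{s-1}\bigr)\,dp .
\]
The last integrand is the measure of the family of all sets meeting $[s-1]$, and $s$ copies of this family are cross-dependent. So it is natural to ask whether the inequality survives without the integrals. It does not for $p>1/s$, as $\mu_p(\{F:|F|>n/s\})\to1$ when $n\to\infty$. For large $s$, our main result shows that it does for all other values of $p$.

\begin{theorem}\label{th:main}
There is an absolute constant $s_0$ with the following property. If $s\ge s_0$, $0<p\le1/s$ and $\cF_1,\dots,\cF_s\subset 2^{[n]}$ are cross-dependent, then
\begin{equation}\label{eq:main}
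\min_i\mu_p(\cF_i)\le 1-(1-p)^{s-1}.
\end{equation}
\end{theorem}

Previously \eqref{eq:main} was known for $p\le 1/(10s)$ and large $s$, see Jain, Mizgerd and Ravichandran \cite{JMR}. For identical families and large $s$ the range $p\le 3/(5s)$ follows from \cite{FK2}. At $p=1/s$ it was open whether the left side stays below an absolute constant smaller than~$1$; this is a question of Babichenko, Feldman, Holzman and Narayan \cite{BFHN} on fair division. No weighted sum can answer it, because one family may be empty and the others full. The following nonlinear inequality answers it for every $s$.

\begin{theorem}\label{th:log}
Let $s\ge2$, let $\cF_1,\dots,\cF_s\subset 2^{[n]}$ be cross-dependent and put $v_i=1-\mu_{1/s}(\cF_i)$. Then
\begin{equation}\label{eq:log}
\sum_{i=1}^s\frac1{\log(1/v_i)}>\frac{s-1}2,
\end{equation}
where a term is $0$ if $v_i=0$ and $\infty$ if $v_i=1$. Moreover, $\min_i\mu_{1/s}(\cF_i)<9/10$.
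\end{theorem}

We shall derive Theorem~\ref{th:main} from a statement about a single layer.

\begin{theorem}\label{th:uniform}
There are absolute constants $s_0$ and $C$ such that for $s\ge s_0$, $k\ge1$ and $n\ge s(k+C\sqrt k)$, cross-dependent families $\cA_1,\dots,\cA_s\subset\binom{[n]}k$ satisfy
\begin{equation}\label{eq:uniform}
\min_i|\cA_i|\le\binom nk-\binom{n-s+1}k .
\end{equation}
\end{theorem}

For identical families this is the Erd\H{o}s Matching Conjecture \cite{E} in the stated range. In general it is the rainbow version of that conjecture \cite{AH,HLS}. For identical families \eqref{eq:uniform} was proved by Frankl \cite{F2} for $n\ge(2s-1)k$, and by Frankl and Kupavskii \cite{FK2} for $n\ge\frac53sk$ and large $s$. For different families it was known for $n\ge C'sk$ with a large constant $C'$ \cite{KLLM}, and for $n>3esk$ and large $s$ \cite{Ku}. Theorem~\ref{th:uniform} lowers the coefficients $\frac53$ and $3e$ to the optimal $1+o(1)$ as $k\to\infty$.

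Recently Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+1)s$ for one family, and Chi, Sun and Wang \cite{CSW} proved the conjecture for one family and all $n$. Both results need $s\ge s_0(k)$. They therefore do not give \eqref{eq:main}, which corresponds to fixed $s$ and $k\to\infty$. (A proof of the full conjecture for one family is announced in \cite{Mi}. The later paper \cite{CSW} regards the conjecture as open, and we make no use of \cite{Mi}.)

Theorems~\ref{th:weights} and \ref{th:equality} are proved in Section~\ref{sec:2}, and Theorem~\ref{th:log} in Section~\ref{sec:3}. Section~\ref{sec:4} contains a stability result, which relies on a probabilistic theorem of Vlassis and Thomas \cite{VT}. It is used in Section~\ref{sec:5} to prove Theorems~\ref{th:uniform} and \ref{th:main}. Applications are collected in Section~\ref{sec:6}.

\section{The proof of the weighted inequality}\label{sec:2}

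For an element $x$ put $\cF(x)=\{F\setminus\{x\}:x\in F\in\cF\}$ and $\cF(\bar x)=\{F\in\cF:x\notin F\}$. These are families on $[n]\setminus\{x\}$. For $0\le j<n$, their densities on layer $j$, averaged over $x$, are $\varphi(j+1)$ and $\varphi(j)$, respectively.

To \emph{give $x$ to $i$} means to replace $\cF_i$ by $\cF_i(x)$ and every other $\cF_l$ by $\cF_l(\bar x)$. This turns $d$-cross-dependent families into $(d-1)$-cross-dependent ones. The next proof is a weighted form of the induction in \cite{F1}.

\begin{proof}[Proof of Theorem~\ref{th:weights}]
We have to show that
\begin{equation}\label{eq:missing}
\sum_{i,j}w_i(j)\bigl(1-\varphi_i(j)\bigr)\ge\min_{t_1+\dots+t_s=d+1}\ \sum_i\sum_{j<t_i}w_i(j).
\end{equation}
One of the families, say $\cF_s$, does not contain $\emptyset$. The corresponding term $w_s(0)$ settles the case $d=0$.

For $d\ge1$ give $x$ to $s$. Apply induction with the weights $w'_s(j)=w_s(j+1)$ and $w'_i(j)=w_i(j)$ for $i<s$, and average over $x$. The left side of \eqref{eq:missing} is then seen to be at least $w_s(0)+\sum_i\sum_{j<t'_i}w'_i(j)$ for some $t'_i$ with sum $d$. Now put $t_s=t'_s+1$ and $t_i=t'_i$ for $i<s$.
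\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:equality}]
Let $D(\cF)$ be the binomial norm of the family of non-members of $\cF$. Call a cross-dependent system on $n$ elements \emph{tight} if $\sum_iD(\cF_i)=n+1$. By \eqref{eq:frankl}, a tight system consists of up-sets. Call an up-set \emph{active} if it does not contain $\emptyset$.

Consider a tight system with at least two active families. No family in it is empty, so all of them contain $[n]$. Give $x$ to an active index $i$. The new sum of the $D$'s is at least $n$ by \eqref{eq:frankl}, and its average over $x$ is exactly $n$. Hence \emph{the new system is tight for every $x$}. It follows that
\[
I(x):=D(\cF_i(\bar x))-D(\cF_i(x))=\sum_lD(\cF_l(\bar x))-n
\]
is the same for all active $i$. Since $I(x)=0$ means that $\cF_i$ does not depend on $x$, \emph{all active families depend on the same elements}.

Now let all $s\ge3$ families be active, so that $n\ge2$, and use induction on $n$. An element with $I(x)=0$ can be deleted, so assume that there is none. Call a family \emph{symmetric} if it is a union of full layers.

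\begin{claim}\label{cl:sym}
If $\{x\}\notin\cF_i$, then $\cF_i(x)$ and all $\cF_l(\bar x)$ with $l\ne i$ are symmetric.
\end{claim}

Indeed, let $i=1$. By induction these families are as in Example~\ref{ex} for some $Y$. Suppose that $y\notin Y\cup\{x\}$. Then $\cF_2(\bar x)$ and $\cF_3(\bar x)$ do not depend on $y$. As $\cF_2$ depends on $y$, so does $\cF_2(x)$, which is therefore active. Giving $x$ to $2$ produces a tight system in which only one of the active families $\cF_2(x)$ and $\cF_3(\bar x)$ depends on $y$. This contradiction shows that $Y=[n]\setminus\{x\}$ and proves the claim.

If $\{x\}\in\cF_i$, then $\cF_i(x)$ is trivially symmetric. So all $\cF_i(x)$ are symmetric, and each layer $j\ge2$ of each $\cF_i$ is full or empty.

Suppose that $\cF_1$ is not symmetric. Then its non-members are $\emptyset$ and the singletons from a set $L$ with $\emptyset\ne L\ne[n]$. We get $I(x)=1+\frac{|L|}{n-1}>1$ for $x\notin L$ and $I(y)=\frac{|L|-1}{n-1}<1$ for $y\in L$. A symmetric family has constant $I$, so $\cF_2$ has the same form, with the same $L$. For $y\in L$ the family $\cF_2(\bar y)$ is symmetric by Claim~\ref{cl:sym}. This forces $L=\{y\}$ and $I(y)=0$, a contradiction.

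Thus $\cF_i=\{F:|F|\ge t_i\}$ for all $i$, and $\sum_it_i=\sum_iD(\cF_i)=n+1$.
\end{proof}

\section{The logarithmic inequality}\label{sec:3}

We again hand out the elements one at a time, but now a potential function chooses the recipient. Let $s\ge2$ and $p=1/s$. The \emph{cost} of an up-set $\cG\subset2^J$ is
\[
c(\cG)=\frac{2}{\log(1/v)},\qquad\text{where } v=1-\mu_p(\cG).
\]
Note that $c(\cG)\le2/\mu_p(\cG)$. Part (ii) below will only be needed in Section~\ref{sec:5}.

\begin{proposition}\label{pr:cost}
Let $\cG_1,\dots,\cG_s\subset2^J$ be up-sets.

{\rm(i)} If $\sum_ic(\cG_i)\le s-1$, then they are not cross-dependent.

{\rm(ii)} Let $1\le K\le s/2$. Let $\cH_i\subset\cG_i$ be up-sets such that $H\setminus\{x\}\in\cG_i$ whenever $x\in H\in\cH_i$. Then {\rm(i)} remains true with $c(\cG_i)$ replaced by
\begin{equation}\label{eq:mincost}
\min\Bigl\{c(\cG_i),\ 2K+\frac2{K\mu_p(\cH_i)}\Bigr\}.
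\end{equation}
\end{proposition}

\begin{proof}
Part (i) is the case $\cH_i=\emptyset$, $K=1$ of (ii). We use induction on $|J|$. If $J=\emptyset$, then finiteness of \eqref{eq:mincost} gives $\emptyset\in\cG_i$ for all $i$.

Otherwise fix $x\in J$. For each $i$ select the expression attaining the minimum in \eqref{eq:mincost}, the first one in case of a tie, and let $y_i$ be its value. Let $z_i$ be the value of the same expression for $\cG_i(\bar x),\cH_i(\bar x)$, and $z_i-\lambda_i$ its value for $\cG_i(x),\cH_i(x)$. Both pairs inherit the hypothesis of (ii), and $0\le z_i-\lambda_i\le y_i\le z_i$. Put $\lambda=\max_i\lambda_i$.

\begin{claim}\label{cl:step}
All $z_i$ are finite, and
\begin{align}
z_i-y_i&\le p\lambda+p(1-p)\lambda^2(z_i-1)&&\text{if }\lambda\le1,\label{eq:small}\\
z_i-y_i&\le\frac{\lambda}{s-1+\lambda}\,z_i&&\text{if }\lambda\ge1.\label{eq:large}
\end{align}
\end{claim}

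Let us first finish the proof. Put $Z=\sum_iz_i$ and recall that $\sum_iy_i\le s-1$. Summing \eqref{eq:small} gives $(1-p(1-p)\lambda^2)(Z-s)\le\lambda-1\le0$, whence $Z-s\le\lambda-1$. Summing \eqref{eq:large} also gives $Z\le s-1+\lambda$. Now give $x$ to an index with $\lambda_i=\lambda$. The new total is at most $Z-\lambda\le s-1$, and induction applies.

To prove the claim, write $y,z$ for $y_i,z_i$.

\emph{The first expression.} Let $v,v_0,v_1$ be the measures of the complements of $\cG_i,\cG_i(\bar x),\cG_i(x)$. Then $v=(1-p)v_0+pv_1$. The case $v=0$ is trivial, so let $v>0$. From $y\le s-1$ we get $v\le e^{-2/(s-1)}<1-p$. Hence $v_0<1$ and $z$ is finite. For $0\le w\le\infty$ we have
\[
-\log(1-p+pe^{-w})\le\frac{pw}{1+(1-p)w/2}.
\]
Indeed, both sides vanish at $0$, and their derivatives satisfy
\[
\frac p{1+(1-p)(e^w-1)}\le\frac p{(1+(1-p)w/2)^2}.
\]
Take $w=\log(v_0/v_1)=\frac2{z-\lambda_i}-\frac2z$. This yields
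$\frac1y-\frac1z\le\frac{p\lambda_i}{z(z-\lambda_i)+(1-p)\lambda_i}$, that is,
\[
z-y\le\rho(\lambda_i),\qquad\text{where }\ \rho(t)=\frac{ptz^2}{z^2-(1-p)t(z-1)}.
\]
On the interval $0\le t\le\max\{1,z\}$ the denominator is positive and $\rho$ is increasing.

If $\lambda\le1$, let $\Delta$ be the denominator at $t=\lambda$. Then $\rho(\lambda)=p\lambda+p(1-p)\lambda^2(z-1)/\Delta$. Since $\Delta-1=(z-1)(z+1-(1-p)\lambda)$ has the sign of $z-1$, we obtain \eqref{eq:small}.

If $\lambda\ge1$, let $t=\min\{\lambda,z\}\ge\lambda_i$. The inequality $\rho(t)\le tz/(s-1+t)$ is equivalent to $(z-t)(z-1+p)\ge0$, which is true. This gives \eqref{eq:large}.

\emph{The second expression.} Let $u,u_0,u_1$ be the measures of $\cH_i,\cH_i(\bar x),\cH_i(x)$. As $\cH_i(x)\subset\cG_i(\bar x)$ and $c(\cG_i)>2/(Ku)$, we have
\[
u_1\le\mu_p(\cG_i)\le 2/c(\cG_i)<Ku.
\]
Since $pK\le1/2$, it follows that $u_0>0$ and $z$ is finite. Direct computation gives
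\[
z-y=p\lambda_i\frac{u_1}u,\qquad \frac{u_1}u-1=(1-p)\lambda_i\frac{Ku_0u_1}{2u}\le(1-p)\lambda_iK .
\]
Now \eqref{eq:small} follows from $z-1\ge K$. Further, $z\ge2K$, $s\ge2K$ and $\lambda_i\le z$ imply $K(s-1+\lambda_i)\le sz$. Hence $z-y\le pK\lambda_i\le\lambda_iz/(s-1+\lambda_i)$, which gives \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:log}]
Apply (i) to the up-sets generated by the $\cF_i$. This proves \eqref{eq:log}. So some $v_i$ exceeds $e^{-2s/(s-1)}$, which is larger than $1/10$ for $s\ge10$. For $s\le9$ consider a uniformly random partition of $[n]$ into $s$ labelled parts. For some $i$ the $i$th part is not in $\cF_i$. Hence $\sum_iv_i\ge1$ and $\max_iv_i\ge1/9$.
\end{proof}

\section{Stability for shifted families}\label{sec:4}

A family is \emph{shifted} if it is closed under replacing an element of a member by a smaller element outside that member. Throughout this section $p=1/s$. Our aim is the following statement.

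\begin{proposition}\label{pr:stab}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $n\ge s\ge1/\delta$, and let $\cF_1,\dots,\cF_s\subset2^{[n]}$ be cross-dependent shifted up-sets with $\mu_p(\cF_i)\ge1-1/e-\delta$ for all $i$. Then a $p$-random set $F$ satisfies
\[
\sum_{i=1}^s\PP\bigl(F\in\cF_i\mid F\cap[s]=\emptyset\bigr)\le\eta s .
\]
\end{proposition}

The first $O(s)$ elements will be treated by linear programming duality. Its connection with tail probabilities goes back to \cite{AFHRS}, and it is used for stability with fixed $k$ in \cite{CLZ,CSW}. The remaining elements, however many there are, will be treated by the next lemma. The lemma is modelled on the Ehrhard--Borell inequality in Gaussian space \cite{Bo}, for which van Handel \cite{vH} gave a proof by a game.

\begin{lemma}\label{le:tail}
For every $\eps>0$ there are $M>0$ and an increasing function $g$ on $[0,1]$, finite except for $g(1)=\infty$, with the following properties.

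{\rm(i)} If $U$ is uniform on $[0,1]$, then the distribution function of $g(U)$ is everywhere within $\eps$ of the standard normal one.

{\rm(ii)} Let $s\ge2$, let $|W|\ge Ms$, and let all elements of $W$ be smaller than all elements of $J$. If $\cG_1,\dots,\cG_s\subset2^{W\cup J}$ are shifted up-sets and
$\sum_ig\bigl(1-\mu_p(\cG_i\cap2^J)\bigr)\le0$, with $\mu_p$ taken on $2^J$, then they are not cross-dependent.
\end{lemma}

\begin{proof}
Let $0<\xi<1<L$ and $h(y)=\min\{y,L\}$. Let $f$ be the probability density on $[-L,\infty)$ with $-f'/f=h-\xi$. Let $\psi$ be its distribution function and $g=\psi^{-1}$. Fix $L$ so large and $\xi$ so small that (i) holds. Let $\kappa>0$ be small in terms of $L$ and $\xi$, and put $M=L/\kappa$. Note that $|f'/f|\le2L$.

We build disjoint sets $P_1,\dots,P_s$, initially empty. Let $J'$ be the part of $J$ not yet handed out, let $F$ be a $p$-random subset of $J'$, and put $y_i=g(\PP(P_i\cup F\notin\cG_i))$. We maintain $\sum_iy_i\le-\kappa q$, where $q$ is the number of elements of $W$ used so far. When $J'=\emptyset$, finiteness of $y_i$ means $P_i\in\cG_i$, as required.

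Take $x\in J'$. Let $z'_i$ be the new value of $y_i$ if $i$ receives $x$, and $z_i$ the new value if another index does. Then $z'_i\le y_i\le z_i$ and
\[
\psi(y_i)=(1-p)\psi(z_i)+p\psi(z'_i).
\]

Suppose first that $z'_i<y_i-\kappa$ for some $i$. Then $\sum_ly_l>-Ls$, so $q<Ms$. Leave $x$ in $J'$ and add an unused element of $W$ to $P_i$. As $\cG_i$ is a shifted up-set, the new value of $y_i$ is at most $z'_i$. So the invariant is kept.

Otherwise $\psi(z_i)-\psi(y_i)\le\psi(y_i)-\psi(z'_i)\le2\kappa f(y_i)$ for all $i$. Hence $z_i\le y_i+4\kappa$ and $\lambda_i:=z_i-z'_i\le5\kappa$. Put $\bar y_i=z_i-p\lambda_i=(1-p)z_i+pz'_i$. By the mean value theorem and the error formula for linear interpolation, there are $a,b\in[z'_i,z_i]$ with
\[
(y_i-\bar y_i)f(a)=\psi(y_i)-\psi(\bar y_i)=\tfrac12p(1-p)\lambda_i^2f'(b).
\]
For small $\kappa$ we have $-f'(b)/f(a)\le h(y_i)$. With $\lambda=\max_i\lambda_i$ we therefore get
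\[
z_i-y_i\le p\lambda_i+\tfrac12p(1-p)\lambda_i^2h(y_i)\le p\lambda+\tfrac12p(1-p)\lambda^2h(y_i),
\]
where the last step uses $h(y_i)\ge-L$ and $\lambda\le1/L$. Since $\sum_ih(y_i)\le\sum_iy_i\le0$, we obtain $\sum_iz_i-\lambda\le\sum_iy_i$. So giving $x$ to an index with $\lambda_i=\lambda$ keeps the invariant.
\end{proof}

The constant $1/e$ comes from the following solution of a conjecture of Gaffke.

\begin{thmVT}[\cite{VT}]
Let $X_1,\dots,X_N$ be independent nonnegative random variables with means at most $1$. Let $(D_0,\dots,D_N)$ be uniform on the simplex $D_l\ge0$, $\sum_lD_l=1$, and put $T(x_1,\dots,x_N)=\PP(\sum_{l\ge1}x_lD_l\le1)$. Then $\PP(T(X_1,\dots,X_N)\le\alpha)\le\alpha$ for all $\alpha\in[0,1]$.
\end{thmVT}

Let $\nu\ne0$ be a finite measure on $(0,\infty)$ with $m=\int x\,d\nu<\infty$. Let $x_1,x_2,\dots$ be the points of a Poisson process with intensity $\nu$, and let $E_1,E_2,\dots$ be independent standard exponential variables. Put
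\[
X(\nu)=\sum_jx_j-m,\qquad Q=\PP\Bigl(\sum_jx_jE_j\le m\Bigm|x_1,x_2,\dots\Bigr).
\]
Then
\begin{equation}\label{eq:VT}
\PP(Q\le\alpha)\le\alpha\qquad(0\le\alpha\le1).
\end{equation}
To see this, give the points independent uniform labels from $[N]$, and let $X_l$ be $N/m$ times the sum of the points labelled $l$. These variables are independent with mean $1$. As $N\to\infty$, the labels are distinct with probability tending to $1$, and any fixed number of the $ND_l$ converge in law to independent exponentials. So $T(X_1,\dots,X_N)\to Q$ in probability, which gives \eqref{eq:VT}.

We also need a classical inequality of Gr\"unbaum type. For fixed positive $x_j$ and $0<t\le\sum_jx_j$,
\begin{equation}\label{eq:grun}
\PP\Bigl(\sum_jx_jE_j\le t\Bigr)\le1-\exp\Bigl(-t\Big/\sum_jx_j\Bigr),
\end{equation}
with strict inequality if there are at least two terms. Indeed, $S=\sum_jx_jE_j$ has a log-concave density, so $\ell(t)=\log\PP(S>t)$ is concave, and $\ell(0)=0$. Jensen's inequality gives $\ell(\EE S)\ge\EE\ell(S)=-1$, strictly unless $S$ is exponential. Finally $\ell(t)\ge t\,\ell(\EE S)/\EE S$.

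Combining the theorem of \cite{VT} with Gr\"unbaum's inequality is the idea behind the proof of Feige's conjecture in \cite{Fu}. Here it gives $\PP(X(\nu)<0)\ge1/e$. We need to know when this is nearly tight.

\begin{lemma}\label{le:poisson}
Let $\nu_1,\nu_2,\dots$ be measures as above, scaled so that each $\omega_l=\min\{x,x^2\}\,\nu_l$ is a probability measure. If $\limsup_l\PP(X(\nu_l)<0)\le1/e$, then $\omega_l$ converges weakly to the unit mass at $1$.
\end{lemma}

\begin{proof}
We may assume that $\omega_l\to\omega$ weakly on $[0,\infty]$. Write $X=X(\nu_l)$. By \eqref{eq:grun}, $X\ge0$ implies $Q\le1-1/e$. Hence \eqref{eq:VT} gives
\[
\PP(X<0,\ Q\le1-1/e)\le\PP(X<0)-1/e\to0 .
\]
For $0<\eps<1$ consider the event
\[
\mathcal E=\Bigl\{\max_jx_j\le\eps,\quad\sum_jx_j^2\ge r\eps^2,\quad-\eps\le X<0\Bigr\}.
\]
Given the points, $Q=\PP(\sum_jx_j(E_j-1)\le-X)$. So on $\mathcal E$ the Berry--Esseen theorem gives $Q\le\frac12+O(r^{-1/2})$. Fix an absolute constant $r$ for which this is below $1-1/e$. Then $\PP(\mathcal E)\to0$ for every fixed $\eps$.

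We first show that $\omega$ vanishes near $0$. Note that $\nu_l((\eps,\infty))\le\eps^{-2}$ and $\int_{x>\eps}x\,d\nu_l\le1/\eps$. Thus the probability that no point exceeds $\eps$ is bounded away from $0$. In the next two paragraphs we condition on this event.

Suppose that $\omega(\{0\})=\sigma^2>0$, and take $\eps$ with $2r\eps^2<\sigma^2$. Choose $\eps_l\to0$ with $\omega_l([0,\eps_l])\to\sigma^2$. The points of size at most $\eps_l$ have sum of squares tending to $\sigma^2$ in probability, and their centred sum is asymptotically normal with variance $\sigma^2$. The rest of $X$ is independent of them and has bounded mean and variance. Hence $\liminf\PP(\mathcal E)>0$, a contradiction.

Suppose next that $\omega(\{0\})=0$ but $0$ is in the support of $\omega$. Choose a small $\eps$ with $\omega((\eps/2,\eps))>0$ and $\omega([0,\eps])<0.01$. Let $X'$ be $X$ minus the sum of the points in $(\eps/2,\eps]$. For large $l$ it has mean in $[-2/\eps,-0.99]$ and variance at most $0.01$. So $-3/\eps\le X'\le-1/2$ with probability at least $1/2$. The points in $(\eps/2,\eps]$ form an initial segment of an i.i.d.\ sequence. The length of this segment is an independent Poisson variable whose mean is bounded away from $0$ and $\infty$. Add the terms of the sequence to $X'$ one by one. The last negative value lies in $[-\eps,0)$ and is reached after $q$ terms, where $\frac1{2\eps}-1\le q\le6/\eps^2$. The length of the segment equals $q$ with probability bounded away from $0$. As $q\ge4r$ for small $\eps$, we again get $\liminf\PP(\mathcal E)>0$.

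Thus $\omega([0,\eps])=0$ for some $\eps>0$. Let $\nu$ be the finite measure $\omega/\min\{x,x^2\}$ on $(0,\infty)$, and put $b=\int x\,d\nu+\omega(\{\infty\})>0$. Then $X$ converges in law to $S-b$, where $S$ is the sum of the points of a Poisson process with intensity $\nu$. Hence $\PP(S<b)\le1/e$.

Put $\theta=\nu([b,\infty))$. Let $S_0$ be the sum of the points smaller than $b$, and $m_0=\EE S_0$. Then $m_0/b+\theta\le1$ and $\PP(S<b)=e^{-\theta}\PP(S_0<b)$.

Assume that $m_0>0$. If $S_0\ge b$, then some $q$ of the points in $[\eps,b)$, with $2\le q\le b/\eps+1$, already have sum at least $b$. Such tuples lie in a compact set on which, by the strict form of \eqref{eq:grun},
\[
\PP\Bigl(\sum_jx_jE_j\le m_0\Bigr)\le\alpha\quad\text{for a constant }\alpha<1-e^{-m_0/b}.
\]
Applying \eqref{eq:VT} to the restriction of $\nu$ to $(0,b)$ yields $\PP(S_0\ge b)\le\alpha$. Therefore $\PP(S<b)>e^{-\theta-m_0/b}\ge1/e$, a contradiction.

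So $m_0=0$ and $\theta=1$. By the definition of $b$, the measure $\nu$ is the unit mass at $b$ and $\omega(\{\infty\})=0$. As $\omega$ has total mass $1$, we get $b=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:stab}]
Suppose that the statement fails for some $\eta$. Let $\eps$ run through a sequence tending to $0$. For each $\eps$ take $M$ and $g$ from Lemma~\ref{le:tail}, and an integer $r$ with $\eps^2\sqrt r\ge2M$. Then take a counterexample with $\delta\le\eps$ and with $s$ sufficiently large in terms of $\eps,M,r$. We may enlarge $n$ by appending elements on which the families do not depend.

Cut an initial segment of $[n]$ into consecutive intervals $B_0,B_1,\dots,B_r$ of length $\lfloor\eps s\rfloor$, and let $J$ be the rest. Put $\theta=\eps-\eps^2/\sqrt r$. For $P\subset B_1\cup\dots\cup B_r$ define
\[
v_i(P)=1-\mu_p(\{G\subset J:P\cup G\in\cF_i\}).
\]
Let $Z_i\subset\mathbb R^{r+1}$ be the set of all vectors
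\[
\bigl(|P\cap B_1|-\theta,\ \dots,\ |P\cap B_r|-\theta,\ g(v_i(P))\bigr)
\]
with $|P|\le\sqrt s$ and $v_i(P)<1$. It is nonempty, for otherwise $\mu_p(\cF_i)=O(\eps)$.

\begin{claim}\label{cl:sep}
The Minkowski sum $\sum_i\operatorname{conv}Z_i$ contains no vector with all coordinates nonpositive.
\end{claim}

Suppose that it contains one. By the Shapley--Folkman lemma (see \cite{St}), this vector is a sum of points of the sets $\operatorname{conv}Z_i$, all but at most $r+1$ of which lie in $Z_i$. Replace each exceptional summand by a point of $Z_i$ with least last coordinate. We obtain sets $P_1,\dots,P_s$ with $\sum_ig(v_i(P_i))\le0$ and
\[
\sum_i|P_i\cap B_j|\le\theta s+(r+1)\sqrt s\le\lfloor\eps s\rfloor-Ms/r\qquad(1\le j\le r).
\]
For each $j$, replace the sets $P_i\cap B_j$ by pairwise disjoint subsets of $B_{j-1}$ of the same sizes. This gives pairwise disjoint sets $P'_i$. The set $W$ of unused elements of $B_0\cup\dots\cup B_r$ has size at least $Ms$. By shiftedness, the families $\{G\subset W\cup J:P'_i\cup G\in\cF_i\}$ satisfy the hypothesis of Lemma~\ref{le:tail}(ii). This contradicts cross-dependence and proves the claim.

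By separation there is a nonzero vector $(a_1,\dots,a_r,\sigma)$ with nonnegative coordinates such that
\begin{equation}\label{eq:dual}
c_1+\dots+c_s>0,
\end{equation}
where $c_i$ is the minimum of its scalar product with the points of $Z_i$.

Let $F$ be $p$-random and $P=F\cap(B_1\cup\dots\cup B_r)$. Let $U$ be uniform on $[0,1]$ and independent of $F$. With probability $1-O(\eps)$ we have $F\cap B_0=\emptyset$ and $|P|\le\sqrt s$. Given this event and $P$, the events $F\in\cF_i$ and $U>v_i(P)$ are equally likely, and the second one implies
\[
\sum_ja_j(|P\cap B_j|-\theta)+\sigma g(U)\ge c_i .
\]

We replace both parts of this sum by Poisson variables. For large $s$, the vector $(|P\cap B_j|)_j$ is within total variation distance $\eps$ of a vector of independent Poisson variables of mean $\eps$. The latter is within $\eps$ of a vector of independent Poisson variables $N_1,\dots,N_r$ of mean $\theta$. This follows from Pinsker's inequality, the relative entropy being at most $r(\eps-\theta)^2/\eps=\eps^3$. Let $N_0$ be a further independent Poisson variable, of mean $\eps^{-2}$. The distribution functions of $g(U)$ and $\eps(N_0-\eps^{-2})$ differ by $O(\eps)$. Put
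\[
X=\sum_{j=1}^ra_j(N_j-\theta)+\sigma\eps(N_0-\eps^{-2}).
\]
We conclude that for every $i$ and every union $B$ of some of $B_1,\dots,B_r$,
\begin{equation}\label{eq:compare}
\PP(F\in\cF_i,\ F\cap B=\emptyset)\le\PP(X\ge c_i,\ N_j=0\text{ for all }B_j\subset B)+O(\eps),
\end{equation}
where the implied constant is absolute.

Now $X$ has the law of $X(\nu)$, where $\nu$ puts mass $\theta$ at each nonzero $a_j$, and mass $\eps^{-2}$ at $\sigma\eps$ if $\sigma>0$. Rescale the separating vector so that $\int\min\{x,x^2\}\,d\nu=1$. Taking $B=\emptyset$ in \eqref{eq:compare} gives
\begin{equation}\label{eq:ci}
\PP(X<c_i)\le1/e+O(\eps)\quad\text{for all }i.
\end{equation}
Some $c_i$ is positive by \eqref{eq:dual}. So Lemma~\ref{le:poisson} applies as $\eps\to0$, and it has three consequences:
\begin{itemize}
\itemsep=0pt
\item[(a)] $X+1$ converges in law to a Poisson variable of mean $1$;
\item[(b)] $\nu((\frac12,\infty))\to1$, and in particular $\sigma\eps\le\frac12$ for small $\eps$;
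\item[(c)] conditioned on the absence of points above $\frac12$, $X\to-1$ in probability.
\end{itemize}

By (a), $\PP(X<c)\ge2/e-o(1)$ for every fixed $c>0$. So \eqref{eq:ci} forces $\max_ic_i\to0$. By \eqref{eq:dual}, all but $o(s)$ indices satisfy $c_i\ge-\frac12$.

Let $B$ be the union of the $B_j$ with $a_j>\frac12$. By (b), $|B|=(1+o(1))s$. By (c) and \eqref{eq:compare}, $\PP(F\in\cF_i,\ F\cap B=\emptyset)=o(1)$ uniformly over the indices with $c_i\ge-\frac12$. The increasing bijection from $[n]\setminus[|B|]$ onto $[n]\setminus B$ increases no element. So, by shiftedness, the same estimate holds with $B$ replaced by $[|B|]$. Passing from $[|B|]$ to $[s]$ changes the probability by $o(1)$.

As $\PP(F\cap[s]=\emptyset)\ge1/4$, the sum in the proposition is $o(s)$. This contradicts the choice of the counterexamples.
\end{proof}

\section{The proof of the sharp bounds}\label{sec:5}

We classify sets by their intersection with $[s]$, as in \cite{F2}. Stability then leaves enough room to apply Proposition~\ref{pr:cost}.

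\begin{proof}[Proof of Theorem~\ref{th:uniform}]
Put $\beta=e^{-8}/3$, so that an up-set of measure at least $1-3\beta$ has cost at most $1/4$. Put $K=100/\beta$ and $\eta=\beta/(100K)$. Take $\delta$ from Proposition~\ref{pr:stab}, and $R\ge1$ with $R^{-2}\le\min\{\beta,\delta/2\}$. Let $C$ and $s_0$ be sufficiently large in terms of these constants. Write $p=1/s$ and $m=n/s\ge C$. Suppose that \eqref{eq:uniform} fails.

\emph{Reductions.} Put $k'=\lfloor m-R\sqrt m\rfloor$. Then $k\le k'$: this is clear if $k\le m/2$, and otherwise $C\sqrt k\ge R\sqrt m$. Fewer than $\binom{n-s+1}k$ of the $k$-sets lie outside $\cA_i$. By the Kruskal--Katona theorem, fewer than $\binom{n-s+1}{k'}$ of the $k'$-sets contain no member of $\cA_i$. Replacing $\cA_i$ by the family of $k'$-sets that do contain one, we may assume that $k=k'$. Simultaneous shifting preserves sizes and cross-dependence (see \cite{HLS}), so we may also assume that all $\cA_i$ are shifted. Let $\cF_i$ be the up-set generated by $\cA_i$. It is shifted as well.

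By Chebyshev's inequality, a binomial variable of mean at least $m-1$ is smaller than $k$ with probability at most $R^{-2}$. The densities of an up-set increase with the layer. Hence an up-set $\cG\subset2^Y$ with density $\alpha$ on layer $k$ or $k-1$ satisfies
\begin{equation}\label{eq:transfer}
\mu_q(\cG)\ge(1-R^{-2})\alpha\qquad\text{whenever }q|Y|\ge m-1 .
\end{equation}
We have $\binom{n-s+1}k/\binom nk\le(1-k/n)^{s-1}\le1/e+\delta/2$. So $\mu_p(\cF_i)\ge1-1/e-\delta$, and Proposition~\ref{pr:stab} applies.

Put $J=[n]\setminus[s]$ and $N=|J|=s(m-1)$. For $i,j\in[s]$ define
\[
\cH_i=\cF_i\cap2^J,\qquad\cG_{ij}=\{G\subset J:G\cup\{j\}\in\cF_i\},\qquad u_i=\mu_p(\cH_i).
\]
Then $\sum_iu_i\le\eta s$. For every permutation $\pi$ of $[s]$, the families $\cG_{i\pi(i)}$ are cross-dependent. By shiftedness, each pair $\cH_i\subset\cG_{ij}$ satisfies the hypothesis of Proposition~\ref{pr:cost}(ii). Let $c_{ij}$ be the value of \eqref{eq:mincost} for this pair.

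Let $a_i$ be the density of $\cH_i$ on layer $k$, and $1-b_{ij}$ the density of $\cG_{ij}$ on layer $k-1$. Put $\gamma_i=1-b_{is}$. The family $\cG_{ij}$ contains $\cG_{is}$, which contains the shadow of $\cH_i$. Hence $a_i\le\gamma_i\le1-b_{ij}$.

Since \eqref{eq:uniform} fails, the members of $\cA_i$ disjoint from $[s-1]$ outnumber the $k$-sets that meet $[s-1]$ and lie outside $\cA_i$. Dividing by $\binom N{k-1}$ and using $\binom Nk\le2s\binom N{k-1}$, we get
\begin{equation}\label{eq:count}
\sum_{j<s}b_{ij}<2sa_i+\gamma_i .
\end{equation}
In particular $\gamma_i>0$. By \eqref{eq:transfer} we have $a_i\le2u_i$ and
\begin{equation}\label{eq:cij}
c_{ij}\le\min\Bigl\{\frac4{\gamma_i},\ 2K+\frac2{Ku_i}\Bigr\},\qquad\text{while }\ c_{ij}\le\frac14\ \text{ if }\ b_{ij}\le\beta .
\end{equation}

\emph{Case 1: some $i$ satisfies $\gamma_i\ge10/s$ or $u_i\ge10/(Ks)$.} Say $i=s$. Then $c_{ss}\le(s-1)/2$ by \eqref{eq:cij}. For each $i$, by \eqref{eq:count}, at most $(2sa_i+\gamma_i)/\beta$ indices $j<s$ have $b_{ij}>\beta$. Hence \eqref{eq:cij} gives
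\[
\sum_{j<s}c_{ij}\le\frac{s-1}4+\frac1\beta\Bigl(8Ksu_i+\frac{8s}K+4\Bigr).
\]
Averaging over the permutations $\pi$ of $[s-1]$, we find one with
\[
\sum_{i<s}c_{i\pi(i)}\le\frac{s-1}4+\frac{8K\eta s^2}{\beta(s-1)}+\frac{8s}{K\beta}+\frac4\beta=(0.41+o(1))s\le\frac{s-1}2 .
\]
Together with $c_{ss}$ the total is at most $s-1$. This contradicts Proposition~\ref{pr:cost}(ii).

\emph{Case 2: $\gamma_i<10/s$ and $u_i<10/(Ks)$ for all $i$.} Now \eqref{eq:count} gives $b_{ij}<40/K+10/s\le\beta$ for all $j<s$. Assume that $\gamma_s$ is the largest of the $\gamma_i$. By \eqref{eq:count} and $a_i\le\gamma_i$, there is a permutation $\pi$ of $[s-1]$ for which the numbers $b_i=b_{i\pi(i)}$ satisfy $\sum_{i<s}b_i\le(2s+1)\gamma_s$.

For $H\in\binom J{k-1}$ let $b_i(H)$ be the proportion of $(k-1)$-subsets of $J\setminus H$ that lie outside $\cG_{i\pi(i)}$. As in \cite{FK2}, we use the spectrum of the Kneser graph on $\binom J{k-1}$. Apart from the degree, its eigenvalues are in absolute value at most $\frac{k-1}{N-k+1}\le\frac1{s-1}$ times the degree \cite{Lo}. So the average of $(b_i(H)-b_i)^2$ over all $H$ is at most $b_i/(s-1)^2$. A proportion $\gamma_s$ of all $H$ belongs to $\cG_{ss}$. Hence some $H\in\cG_{ss}$ satisfies
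\[
\sum_{i<s}(b_i(H)-b_i)^2\le\frac{2s+1}{(s-1)^2}\le\beta^2 .
\]
For this $H$ all $b_i(H)$ are at most $2\beta$. As $|J\setminus H|\ge(s-1)(m-1)$, \eqref{eq:transfer} shows that each of the $s-1$ families $\cG_{i\pi(i)}\cap2^{J\setminus H}$ has $\mu_{1/(s-1)}$-measure at least $1-3\beta$. Their total cost is at most $(s-1)/4\le s-2$. By Proposition~\ref{pr:cost}(i), applied with $s-1$ in place of $s$, they have pairwise disjoint members, one from each. Together with $H$ these contradict cross-dependence.
\end{proof}

The last step is the usual passage from layers to biased measures, cf.\ \cite{JMR}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By continuity we may assume that $p<1/s$. Let $N\to\infty$, put $k=\lfloor pN\rfloor$ and
$\cA_i=\{A\in\binom{[N]}k:A\cap[n]\in\cF_i\}$. These families are cross-dependent, and $N\ge s(k+C\sqrt k)$ for large $N$. Apply \eqref{eq:uniform} and divide by $\binom Nk$. The two sides tend to those of \eqref{eq:main}.
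\end{proof}

\section{Applications and outlook}\label{sec:6}

Theorem~\ref{th:weights} contains the multi-layered inequality of \cite{F1}. Indeed, let $d=n=k_1+\dots+k_s+r$, and let $w_i$ be the indicator of $\{k_i,\dots,k_i+r\}$. Then $\sum_i(t_i-k_i)=r+1$, so the right side of \eqref{eq:missing} is at least $r+1$. More generally, we obtain every valid linear inequality between the densities.

\begin{corollary}
The convex hull of the density vectors $(\varphi_i(j))_{i,j}$ of $d$-cross-dependent families consists of the nonnegative vectors lying coordinatewise below a convex combination of the density vectors of the systems $\cF_i=\{F:|F|\ge t_i\}$ with $\sum_it_i=d+1$.
\end{corollary}

\begin{proof}
Deleting layers preserves $d$-cross-dependence, so all these vectors belong to the hull. A nonnegative vector outside this set is separated from it by a functional with nonnegative coefficients. By \eqref{eq:weights}, such a vector lies outside the hull.
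\end{proof}

Our second application is to fair division. Suppose that $s\ge2$ agents value the subsets of $[n]$ by monotone functions $V_1,\dots,V_s$, and let $F$ be a $(1/s)$-random set. Following \cite{BFHN}, a partition $F_1,\dots,F_s$ of $[n]$ is \emph{$q$-fair} if $\PP(V_i(F)\le V_i(F_i))\ge q$ for every $i$. Assuming the rainbow Erd\H{o}s Matching Conjecture, $q$-fair partitions were shown to exist for $q=1/(2e)$ in \cite{BFHN} and for $q=1/e$ in \cite{JMR}. We need no such assumption.

\begin{corollary}
A $\frac1{10}$-fair partition always exists. For $s\ge s_0$ a $q$-fair partition always exists with $q=(1-1/s)^{s-1}>1/e$, and this value is best possible.
\end{corollary}

\begin{proof}
The sets $G$ with $\PP(V_i(F)\le V_i(G))\ge q$ form an up-set of $\mu_{1/s}$-measure greater than $1-q$. By Theorem~\ref{th:log} or Theorem~\ref{th:main}, respectively, these up-sets are not cross-dependent. Leftover elements may be distributed arbitrarily. For optimality take $n=s-1$ and $V_i(G)=|G|$.
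\end{proof}

Two questions remain open here. First, we expect \eqref{eq:main} to hold for every $s\ge2$. For $s<s_0$ we only have Theorem~\ref{th:log}, and the compactness argument of Section~\ref{sec:4} provides no explicit value of $s_0$. Second, Theorem~\ref{th:uniform} leaves out the window $sk\le n<s(k+C\sqrt k)$. At its lower end the family $\binom{[sk-1]}k$ violates \eqref{eq:uniform}, so a proof of the Erd\H{o}s Matching Conjecture for all $s\ge s_0$ would need a stability theorem with two extremal families.

\end{document}
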